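\documentclass{amsart}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{clause}
\newenvironment{parts}{\begin{list}{\textup{(\thetheorem.\theclause)}}%
{\usecounter{clause}\setlength{\leftmargin}{0.45in}\setlength{\labelwidth}{0.4in}}}%
{\end{list}}
\newcommand{\pt}[2]{\textup{(\ref{#1}.\ref{#2})}}

\begin{document}

\title[Powers as Products of Commutators]{Powers as Products of Commutators in Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F67; Secondary 20F12, 57K32}

\begin{abstract}
The first accumulation point of stable commutator length is determined for
every nonelementary hyperbolic group; its least value is $1/6$ for torsion-free
groups and $3/10$ for closed orientable hyperbolic $3$-manifolds.
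\end{abstract}

\maketitle

If $V$ is a nontrivial element of a free group and $m\ge2$, then $V^m$ is not a
commutator, by a theorem of M.~P.~Sch\"utzenberger \cite{Sch}. More generally,
A.~J.~Duncan and J.~Howie \cite{DH} showed that $V^m$ is a product of $k$
commutators only if $2k-1\ge m$. In a word hyperbolic group $G$ such statements
can fail for short elements, and one asks how much survives for long ones.

The question is usually put as follows. The \emph{stable commutator length}
$\scl(V)$ is the infimum of the ratios $k/m$, $m\ge1$, for which $V^m$ is a
product of $k$ commutators. Its \emph{first accumulation point}
$\delta_\infty(G)$ is the infimum of the numbers $r$ such that infinitely many
conjugacy classes have $\scl\le r$. D.~Calegari \cite{CalLength} proved that
$1/12\le\delta_\infty\le1/2$ for the fundamental groups of closed hyperbolic
manifolds, and Calegari and K.~Fujiwara \cite{CF} proved the same for all
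nonelementary torsion-free hyperbolic groups. As far as we know, these are still
the best general bounds. Here we find the exact value.

Let $N(G)$ be the least $n\ge2$ for which there are $h_1,\dots,h_n\in G$ and
distinct points $\xi,\eta$ of the boundary $\partial G$ with
\begin{equation}\label{cycle}
h_1h_2\cdots h_n=1,\qquad h_1\xi=h_2\xi=\dots=h_n\xi=\eta,
\end{equation}
and let $N(G)=\infty$ if there is no such $n$. For torsion-free $G$ this is the
least $n\ge2$ for which a relation $hx^{a_1}hx^{a_2}\cdots hx^{a_n}=1$ holds
between noncommuting elements $h$ and $x$; see Lemma~\ref{alg}.

\begin{theorem}\label{main}
Let $G$ be a nonelementary hyperbolic group and let $N=N(G)$. Then
\[ \delta_\infty(G)=\frac12-\frac1N. \]
Moreover,
\begin{parts}
\item\label{lower} for each integer $n$ with $3\le n\le N$, every $V$ outside
finitely many conjugacy classes has the following property: if $m,k\ge1$ and
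$V^m$ is a product of $k$ commutators, then $2k-1\ge m(1-2/n)$;
\item\label{upper} if $N$ is finite, there are infinitely many conjugacy classes
of commutators $V$ such that a product of $N$ conjugates of $V$ is trivial and
$\scl(V)=1/2-1/N$;
\item\label{values} the values of $N$ on nonelementary torsion-free hyperbolic
groups are exactly $3,4,5,\dots$ and $\infty$;
\item\label{weeks} if $G$ is the fundamental group of a closed orientable
hyperbolic $3$-manifold, then $N\ge5$, with equality for the Weeks manifold.
\end{parts}
\end{theorem}

Taking $n=\min(N,5)$ in \pt{main}{lower} and using the other three parts, we
obtain the optimal constants.

\begin{corollary}\label{cor}
Let $G$ be a nonelementary torsion-free hyperbolic group. For $V$ outside
finitely many conjugacy classes, $\scl(V)\ge1/6$, and a power $V^m$ with $m\ge2$
is a commutator only if $m=2$ and $N(G)\le4$, or $m=N(G)=3$. If $G$ is the
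fundamental group of a closed orientable hyperbolic $3$-manifold, then for $V$
outside finitely many conjugacy classes, $\scl(V)\ge3/10$ and no proper power of
$V$ is a commutator. Neither $1/6$ nor $3/10$ can be increased.
\end{corollary}

The extremal elements are explicit. For instance, the group of the Weeks
manifold is
\begin{equation}\label{W}
\langle a,b~;~ababab^{-1}a^2b^{-1}=bababa^{-1}b^2a^{-1}=1\rangle
\end{equation}
(see \cite{CD}), and the proof shows that $\scl(b^{-M}ab^Ma^{-1})=3/10$ there
for all large $M$. When $N$ is finite, only finitely many classes have
$\scl<\delta_\infty$. We do not know whether this remains true when $N=\infty$.

Our method comes from the classification by L.~P.~Comerford, C.~C.~Edmunds and
G.~Rosenberger \cite{CER} of the commutators that are proper powers in a free
product. They write $V^m$ in one of the forms of M.~J.~Wicks \cite{Wicks} and
compare the positions, modulo the period $V$, of a subword and its inverse. An
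overlap of the two forces an element of order two, and the other extreme
configurations force torsion as well, as in the case $V=AB$, $A^3=B^3=1$,
$m=3$. We carry out this comparison up to bounded error and in every genus, and
it forces a solution of \eqref{cycle}.

Bounds of the shape $1/2-1/n$ are known for groups acting on trees. They were
found for free products by L.~Chen \cite{Chen} and by S.~V.~Ivanov and
A.~A.~Klyachko \cite{IK}, and for graphs of groups by Chen and N.~Heuer
\cite{CH}, whose relative torsion condition on edge groups is the model for
$N(G)$. The winding count \eqref{count} below is akin to the counts in those
papers. E.~V.~Frenkel and Klyachko \cite{FK} extended Sch\"utzenberger's theorem
to torsion-free groups with sufficiently small cancellation. The commutator
identity behind \pt{main}{upper} is a familiar source of generalized torsion
\cite{NR}, and the resulting upper bound for $\scl$ appears in \cite{IMT}.

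We use the following standard facts about a hyperbolic group $G$; see \cite{GH}.
An element $x$ of infinite order fixes exactly two boundary points $x^+,x^-$.
These have the same stabilizer, which is cyclic if $G$ is torsion-free. The
limit set of an infinite subgroup is the closure of the set of points $x^+$,
where $x$ runs over its elements of infinite order.

\begin{lemma}\label{alg}
Suppose that \eqref{cycle} holds with $\xi\ne\eta$. Then
\begin{parts}
\item\label{cent} some $x$ of infinite order commutes with every $h_1^{-1}h_i$
and has $h_1x^+\ne x^+$;
\item\label{tf} if $G$ is torsion-free, then $n\ge3$, and $h_i=hx^{a_i}$ for some
noncommuting $h,x$ and integers $a_i$.
\end{parts}
Conversely, if $G$ is torsion-free, a relation $hx^{a_1}\cdots hx^{a_n}=1$ between
noncommuting elements gives a solution of \eqref{cycle} with $\xi\ne\eta$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{alg}]
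Let $g_0,g_1,\dots$ be a geodesic ray to $\xi$. Each $c_i=h_1^{-1}h_i$ fixes
$\xi$, so the elements $g_t^{-1}c_ig_t$ have bounded length. Along a subsequence
$t_0<t_1<\cdots$ they do not depend on $t$. The elements $g_{t_j}g_{t_0}^{-1}$
then centralize every $c_i$ and converge to $\xi$. Thus $\xi$ is in the limit set
of the centralizer of $\{c_1,\dots,c_n\}$. Since $h_1$ moves all points near
$\xi$, \pt{alg}{cent} follows.

Let $G$ be torsion-free. Replacing $x$ by a generator of the stabilizer of $x^+$
makes each $c_i$ a power of $x$, and we take $h=h_1$. If $n=2$, then $h_1$
interchanges $\xi$ and $\eta$; but $h_1$ has infinite order and so has the same
fixed points as $h_1^2$. For the converse take $\xi=x^+$ and $\eta=h\xi$.
\end{proof}

We turn to the setting for \pt{main}{lower}. Fix a Cayley graph $\Gamma$ of $G$
with respect to a finite generating set, and an integer $n$ with $3\le n\le N(G)$.
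A \emph{constant} may depend on $\Gamma$ and $n$, but not on $V$, $m$ or $k$. Let
$V$ be a shortest word representing its conjugacy class, and let $L$ be its
length. We assume that $L$ exceeds a constant, to be enlarged finitely many
times; this excludes finitely many classes. Every subword of $\cdots VVV\cdots$
of length at most $L$ is geodesic. Hence the paths spelling this periodic word
are quasigeodesics, with constants independent of $V$
\cite[Theorem III.H.1.13]{BH}.

Suppose that $V^m$ is a product of $k\ge1$ commutators. Let $S$ be an oriented
surface of genus $k$ with one boundary circle, divided into $mL$ unit edges
spelling $V^m$. The equation gives a homomorphism $\pi_1S\to G$ and an
equivariant map $f$ from the boundary of the universal cover of $S$ to $\Gamma$,
under which each boundary line spells $\cdots VVV\cdots$. The \emph{phase} of a
boundary vertex is its position in the word $V$, an integer modulo $L$. We write
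$s+t$ for the vertex $t$ steps after $s$. The \emph{width} of an arc in $S$
joining two boundary vertices is the distance between the images under $f$ of
the endpoints of a lift. When applying $f$ to the vertices of a disc in $S$, we
tacitly lift the disc.

Our substitute for Wicks forms rests on the next lemma. It is a version, with
control of orientation, of a lemma of A.~Yu.~Ol'shanskii on polygons \cite{Ol}.
All segments in $\Gamma$ begin and end at vertices.

\begin{lemma}\label{polygon}
There is a constant $K$ such that for every $\ell>0$ there is $A=A(\ell)$ with the
following property. Suppose that an oriented closed polygon in $\Gamma$ has $t$
geodesic sides, and that some of them, of total length greater than $At$, are
marked. Then there are segments $I$ of a marked side and $I'$ of a different
side such that the initial point of each is within $K$ of the terminal point of
the other. Each has length at least $\ell$ and is at distance at least $\ell$
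from the endpoints of its side.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{polygon}]
We may assume $t\ge3$. Consider first a polygon in a real hyperbolic space
$\mathbb H$, and triangulate it by diagonals. At each corner of each triangle,
match the points of the two sides that are equidistant from the vertex, as far
as the points of tangency with the inscribed circle. Suppose that the angle is
$\alpha$ and that the points of tangency are at distance $r$ from the vertex.
The distance $D$ between the matched points at distance $r-\tau$ from the vertex
satisfies
\[ D/2\le\sinh(D/2)=\sinh(r-\tau)\sin(\alpha/2)
\le e^{-\tau}\sinh r\,\sin(\alpha/2)\le e^{-\tau}, \]
because the inscribed circle has diameter at most $\log3$. So the integral of
$D$ over a corner is at most $2$. In a degenerate triangle, matched points
coincide.

Start at a point $p$ of the perimeter and follow the matchings from triangle to
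triangle. The dual graph is a tree, so unless we meet a point of tangency we
arrive at a point $p^*$ on a different side. The exceptional points and the
vertices cut the perimeter into at most $4t$ intervals, on each of which
$p\mapsto p^*$ is an isometry reversing the orientation. A matched pair in a
triangle is used by at most two points $p$, and therefore
$\int\dist(p,p^*)\,dp\le12t$. Thus $\dist(p,p^*)\le1$ outside a set of measure
$12t$. By convexity of the distance function, this inequality defines a
subinterval of each of our intervals. If the marked length exceeds
$(12+12\ell')t$, one of the marked subintervals has length at least $3\ell'$.
Its middle third and the image of that third prove the lemma in $\mathbb H$,
with $K=1$ and $\ell=\ell'$.

By a theorem of M.~Bonk and O.~Schramm \cite[Theorem 1.1]{BS}, there are a map
$F$ from $\Gamma$ to some $\mathbb H$ and a number $\lambda>0$ such that
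$\dist(Fp,Fq)-\lambda\dist(p,q)$ is bounded. Given a polygon in $\Gamma$, join
the images of its corners by geodesics. By stability of quasigeodesics, the
point at distance $\tau$ along a new side is boundedly close to the image of a
vertex at distance $\tau/\lambda+O(1)$ along the old side. The segments found in
$\mathbb H$ thus give the required segments in $\Gamma$ when $\ell'$ is large
enough, with $K$ independent of $\ell'$.
\end{proof}

Fix $K$. Fix also $\ell_0>K$ so large that a subword of $\cdots VVV\cdots$ of
length at least $\ell_0$ has length greater than $K$ in $G$, and put
$A=A(\ell_0)$.

A \emph{band} $B$ is an embedded rectangle in $S$ meeting $\partial S$ in two
opposite \emph{sides}, each made of at least $\ell_0$ edges, whose two
\emph{ends} are arcs of width at most $K$. Its length $|B|$ is the sum of the
lengths of its sides. The sides play the part of the subwords $X$ and $X^{-1}$
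of a Wicks form, viewed on a surface as by M.~Culler \cite{Culler}.

The \emph{regions} of a system of pairwise disjoint bands are the closures of the
components of its complement. For a region $U$, let $e(U)$ be the number of band
ends on $\partial U$, let $u(U)$ be the length of $U\cap\partial S$, and put
\[ \kappa(U)=e(U)-2\chi(U). \]
If there are $\nu$ bands, then $\sum\chi(U)=\chi(S)+\nu$, and so
\begin{equation}\label{GB}
\sum_U\kappa(U)=-2\chi(S)=2(2k-1).
\end{equation}

\begin{lemma}\label{form}
There is a system of bands in which every region $U$ satisfies $\kappa(U)\ge1$
and $u(U)\le12A\kappa(U)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{form}]
Choose a system, possibly empty, of greatest total length. No region is a disc
with one end. Indeed, the sides of its band and the segment between them would
form a path of length at least $\ell_0$, homotopic to the other end of the band,
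contrary to the choice of $\ell_0$. No region is a disc with two ends. If the
ends belonged to one band, $S$ would be an annulus; otherwise the disc and the
two bands would form a band of greater total length. A region with no ends is
$S$ itself. Hence $\kappa(U)\ge1$ for all $U$.

Cut a region $U$ into a disc along $1-\chi(U)$ arcs, with disjoint interiors and
with endpoints at vertices of $\partial S$, chosen to have least total width.
The boundary of the disc gives a closed polygon in $\Gamma$, as follows. Replace
the band ends and the two copies of each cutting arc by geodesics. Divide the
segments of $\partial S$ into as few pieces of length at most $L$ as possible,
and mark these pieces. The number of sides is at most
\[ 2e(U)+4(1-\chi(U))+u(U)/L\le6\kappa(U)+u(U)/L. \]
We may assume $L\ge2A$. If $u(U)>12A\kappa(U)$, then Lemma~\ref{polygon} with
$\ell=\ell_0$ provides segments $I$ and $I'$.

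The side containing $I'$ is too long to be a band end. If it is marked, then $I$
and $I'$ are the sides of a new band in the disc, contrary to maximality. So it
is a copy of a cutting arc, with endpoints $a$ and $b$, say. A point of this side
at distance more than $K$ from $f(a)$ and $f(b)$ is within $K$ of $f(q)$, where
$q$ is a vertex interior to a marked side. Both diagonals $qa$ and $qb$ therefore
have smaller width than the cutting arc. One of them separates the two copies of
that arc. Cutting along this diagonal and regluing the two copies gives a disc
again, contrary to minimality.
\end{proof}

The hypothesis $n\le N(G)$ enters only through the following observation.

\begin{lemma}\label{compact}
For every $D$ there is a positive integer $R=R(D)$ for which the following is
impossible: $\gamma\colon[-R,R]\to\Gamma$ is a geodesic with $\gamma(0)=1$, and
$h_1\cdots h_d=1$, where $1\le d<n$ and
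\[ \dist(1,h_i)\le D,\qquad\dist(\gamma(R),h_i\gamma(-R))\le D
\qquad(1\le i\le d). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{compact}]
Suppose that there are examples with $R\to\infty$. Along a subsequence, $d$ and
the $h_i$ are fixed, $\gamma(-R)\to\xi$, and $\gamma(R)\to\eta$. The geodesics
pass through $1$, so $\xi\ne\eta$, while $h_i\xi=\eta$ for all $i$. This is
absurd if $d=1$, and otherwise gives $N(G)\le d<n$.
\end{proof}

The proof shows that all sufficiently large $R$ will do, so we take $R(D)$ to be
nondecreasing in $D$.

It remains to compare the positions of the two sides of a band modulo the period;
this is the counterpart of \cite[Lemma 5]{CER}. Each end of a band joins the
initial vertex $s$ of one side to the terminal vertex $r$ of the other. Its
\emph{offset} is the phase of $s$ minus the phase of $r$.

\begin{lemma}\label{overlap}
There are a constant $C$ and a positive nondecreasing function $\psi$, depending
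only on $\Gamma$ and $n$, with these properties.
\begin{parts}
\item\label{beta} The offsets of the two ends of any band $B$ are represented by
integers $\beta,\beta'\ge-C$ with $\beta+\beta'=L-|B|$.
\item\label{disc} Choose such integers for a system of bands. Let $U$ be a disc
region with $e(U)<n$, and suppose that the integers at its ends have sum $u(U)$.
If $u(U)\le z$ and $\psi(z)\le L$, then some band with an end on $\partial U$ has
length at most $\psi(z)$.
\end{parts}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{overlap}]
Let a band have sides of lengths $\ell\le\ell'$, and let $s,r$ be the vertices of
one end, as above. The paths $f(s+t)$ and $f(r-t)$ along its sides are
quasigeodesics whose corresponding endpoints are within $K$. So both lie within
a constant $K'$ of a geodesic $\sigma$ joining the endpoints of the shorter one.
Both are geodesic for $t\le L$. It follows that $\min(L,\ell')\le\ell+2K'$. It
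also follows that, for $t\le\min(L,\ell)$, each of $f(s+t)$ and $f(r-t)$ is
within $K'$ of a point of $\sigma$ whose parameter is within $K+K'$ of $t$.
With $K_1=2K+4K'$, which we may take to be an integer, we conclude that
\begin{equation}\label{travel}
\dist(f(s+t),f(r-t))\le K_1\quad\text{for }0\le t\le\min(L,|B|/2)-K_1.
\end{equation}

Put $R=R(K_1+1)$ and $C=2(R+K_1)+1$, and assume $L\ge2C+1$. Represent the offset
of the given end by $\beta$ with $-C\le\beta<L-C$. Then $\beta'=L-|B|-\beta$
represents the offset of the other end. Suppose that $\beta'<-C$, and let
$t=\lceil(L-\beta)/2\rceil$. Our inequalities give
\[ R\le t,\qquad t+R\le\min(L,|B|/2)-K_1. \]
The vertex $a=s+t$ has the same phase as $b=r-t+\varepsilon$ for some
$\varepsilon\in\{0,1\}$. Hence
\[ \gamma(\tau)=f(a)^{-1}f(a+\tau)=f(b)^{-1}f(b+\tau), \]
and this path is geodesic on $[-R,R]$. Put $h=f(a)^{-1}f(b)$. Applying
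\eqref{travel} at $t$ and $t\pm R$ bounds each of
\[ \dist(1,h),\qquad\dist(\gamma(R),h\gamma(-R)),\qquad
\dist(\gamma(R),h^{-1}\gamma(-R)) \]
by $K_1+1$. Since $hh^{-1}=1$ and $2<n$, this contradicts Lemma~\ref{compact}.
This proves \pt{overlap}{beta}.

For \pt{overlap}{disc}, put $y=2z+2nC$, let $R$ now denote $R(K_1+2y)$, and
define $\psi(z)=2(R+K_1)$. Let $d=e(U)$. The oriented boundary of $U$ consists of
segments $J_1,\dots,J_d$ of $\partial S$ and of band ends. The $i$th end leads
from the last vertex $s_i$ of $J_i$ to the first vertex $r_i$ of $J_{i+1}$, with
indices modulo $d$; let $\beta_i$ be its integer. Lift the phase to an integer
along $\partial U$, by letting it increase by one along each edge and decrease by
$\beta_i$ across the $i$th end. Since $\sum\beta_i=u(U)$, the lift returns to its
initial value $p$. Since $\beta_i\ge-C$, its total variation is at most $y$.

Lift $U$ to the universal cover. On the boundary line containing $J_i$ there is
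then a vertex $a_i$ of phase $p$ within $y$ steps of both endpoints of $J_i$. The
path $\gamma(\tau)=f(a_i)^{-1}f(a_i+\tau)$ does not depend on $i$, and is
geodesic on $[-R,R]$ because $2R\le L$. The elements $h_i=f(a_i)^{-1}f(a_{i+1})$
have product $1$ and length at most $K+2y$. If all the bands at $U$ were longer
than $\psi(z)$, then \eqref{travel} would give
\[ \dist(\gamma(R),h_i\gamma(-R))\le\dist(f(s_i+R),f(r_i-R))+2y\le K_1+2y \]
for every $i$, again contradicting Lemma~\ref{compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take the four parts in turn. The formula for $\delta_\infty$ is obtained at
the end of the second.

\subsection*{Part \pt{main}{lower}}
Start with the system of Lemma~\ref{form}, and fix integers $\beta$ as in
\pt{overlap}{beta}. For a region $U$ of this system or of any subsystem, put
\[ j(U)=\frac1L\Bigl(\sum_{\text{ends on }\partial U}\beta\;-\;u(U)\Bigr). \]
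This is an integer, since the phase returns to its initial value around each
component of $\partial U$. If there are $\nu$ bands, then
$L\sum j(U)=\sum_B(L-|B|)-\sum u(U)=\nu L-mL$. Consequently
\begin{equation}\label{count}
\sum_U\bigl(\chi(U)-j(U)\bigr)=m-(2k-1).
\end{equation}

Call $U$ \emph{bad} if it is a disc with $j(U)=0$ and $e(U)<n$. We remove the bad
regions by deleting bands. A deletion joins the band to the one or two regions
at its ends, and $\kappa$ of the new region is the sum of $\kappa$ over those
regions. In particular we always have $\kappa(U)\ge1$ and
$e(U)\le\kappa(U)+2\le3\kappa(U)$.

Put $z_1=12An$ and $z_{i+1}=2z_i+\psi(z_i)$, and assume $L\ge\psi(z_n)$. We
maintain the condition that every disc region with $\kappa(U)=i\le n$ has
$u(U)\le z_i$. It holds at the start. If $U$ is bad, then $\kappa(U)<n$, and by
\pt{overlap}{disc} some band at $U$ has length at most $\psi(z_{\kappa(U)})$.
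Delete that band. If the new region is a disc with $\kappa=i\le n$, it was formed
from two distinct discs with $\kappa\le i-1$, so it has
$u\le2z_{i-1}+\psi(z_{i-1})=z_i$. The condition is thus preserved, and after
finitely many deletions no bad region remains.

Let $U$ be a region of the final system. The original regions inside it have at
most $3\kappa(U)$ ends in all, and every deleted band has length at most
$\psi(z_n)$. Therefore $u(U)\le A'\kappa(U)$, where $A'=12A+2\psi(z_n)$. Assuming
$L\ge2n(3C+A')$, we get
\[ -j(U)\le\frac{Ce(U)+u(U)}L\le\frac{\kappa(U)}{2n}. \]
We claim that
\[ \chi(U)-j(U)\le\frac{\kappa(U)}{n-2}. \]
If $j(U)\ge1$, or if $j(U)=0$ and $U$ is not a disc, the left side is at most
zero. If $j(U)=0$ and $U$ is a disc, the left side is $1$, and
$\kappa(U)=e(U)-2\ge n-2$ because $U$ is not bad. If $j(U)\le-1$, the left side
is at most $-2j(U)\le\kappa(U)/n$. This proves the claim. Summing it, and using
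\eqref{GB} and \eqref{count}, gives
\[ m-(2k-1)\le\frac{2(2k-1)}{n-2}, \]
that is, $2k-1\ge m(1-2/n)$. In particular $\scl(V)\ge1/2-1/n$.

\subsection*{Part \pt{main}{upper}}
Let $x$ have infinite order and let $hx^+\ne x^+$. Then also $hx^-\ne x^-$. Put
$y=hxh^{-1}$ and consider the commutators
\[ V_M=x^{-M}y^M\qquad(M\ge1). \]
The Gromov products $(x^M\cdot y^M)_1$ and $(x^{-M}\cdot y^{-M})_1$ are bounded
independently of $M$. For large $M$, therefore, the broken geodesics with
successive pieces $x^{-M},y^M,x^{-M},\dots$ are uniform quasigeodesics. The
stable word length of $V_M$ thus tends to infinity, and no conjugacy class
contains $V_M$ for infinitely many $M$.

If $N$ is finite, take a solution of \eqref{cycle} with $n=N$, choose $x$ by
\pt{alg}{cent}, and let $h=h_1$. Then $h_ix^Mh_i^{-1}=x^MV_M$ for every $i$.
Conjugating $x^M$ by $h_1\cdots h_N=1$, one factor at a time, gives
\[ \prod_{i=0}^{N-1}(h_1\cdots h_i)V_M(h_1\cdots h_i)^{-1}=1. \]
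Now if a compact connected oriented surface $\Sigma$ with $\chi(\Sigma)\le0$ maps
to a $K(G,1)$, and its $q\ge1$ boundary circles all represent $V$, then
$\scl(V)\le-\chi(\Sigma)/2q$ \cite[Proposition 2.10]{CalBook}. A sphere with $N$
holes shows that $\scl(V_M)\le1/2-1/N$. Equality holds for large $M$, by
\pt{main}{lower} if $N\ge3$ and trivially if $N=2$. This proves
\pt{main}{upper}, and with \pt{main}{lower} it gives $\delta_\infty=1/2-1/N$.

If $N=\infty$, then \pt{main}{lower} gives $\delta_\infty\ge1/2$. Elements $x,h$
as above exist because $G$ is nonelementary, and a torus with one hole shows that
$\scl(V_M)\le1/2$. So $\delta_\infty=1/2$.

\subsection*{Part \pt{main}{values}}
By \pt{alg}{tf}, $N\ge3$ for torsion-free groups. A free group is bi-orderable,
so no nonempty product of conjugates of a nontrivial element is trivial, and
$N=\infty$ by \pt{main}{upper}.

For the finite values we use the torsion-free groups
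\[ G_\varphi=\langle F,x~;~xwx^{-1}=\varphi(w),\ w\in F\rangle, \]
where $\varphi$ is an injective endomorphism of a free group $F$ of finite rank.
By a theorem of J.~P.~Mutanguha \cite{Mut}, $G_\varphi$ is hyperbolic unless
\begin{equation}\label{periodic}
\varphi^p(w)\text{ is conjugate to }w^q\text{ in }F\text{ for some }w\ne1
\text{ and }p,q\ge1.
\end{equation}
Roots in $F$ are unique, so in \eqref{periodic} we may assume that $w$ is not a
proper power.

First let $\varphi$ be the automorphism $a\mapsto b$, $b\mapsto c$,
$c\mapsto(ab)^{-1}$ of $F(a,b,c)$. In \eqref{periodic} we would have $q=1$, so
that $\varphi^{-2p}$, composed with an inner automorphism, would fix $w$. On the
abelianization, $\varphi$ has characteristic polynomial $t^3+t+1$. Hence
$\varphi^{-2p}$ has one eigenvalue greater than $1$ and two of modulus less than
$1$. S.~M.~Gersten and J.~R.~Stallings \cite{GS} proved that an automorphism of
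this kind, in rank at least three, fixes no nontrivial element. So $G_\varphi$ is
hyperbolic. In it $axax^2ax^{-3}=1$, and $a$ does not commute with $x$. Thus
$N=3$.

Now let $n\ge4$, put $r=n-2$, and let $\varphi$ be the endomorphism
$a\mapsto b$, $b\mapsto(a^rb)^{-1}$ of $F=F(a,b)$. It is an automorphism followed
by the injection $a\mapsto a^r$, $b\mapsto b$. On the abelianization its
characteristic polynomial is $t^2+t+r$, with nonreal roots $\lambda,\bar\lambda$
of modulus $\sqrt r$. The ratio $\lambda/\bar\lambda$ is not a root of unity,
since $\lambda/\bar\lambda+\bar\lambda/\lambda=1/r-2$ is not an algebraic
integer. Let $F=F_1\supset F_2\supset\cdots$ be the lower central series. On the
free abelian group $F_s/F_{s+1}$, each eigenvalue of $\varphi$ has the form
$\lambda^i\bar\lambda^j$ with $i+j=s$. For $s=2$ the only eigenvalue is $r$.

Suppose that \eqref{periodic} holds with $w\in F_s\setminus F_{s+1}$. Then
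$q=(\lambda^i\bar\lambda^j)^p$ for some $i+j=s$. As $q$ is real, $i=j$. So
$w\in F_2$ and $q>1$. But $\varphi$ takes nontrivial elements of $F_2$ that are
not proper powers to elements of the same kind. Indeed, a nontrivial element of
$F_2$ has cyclic length at least two in $\langle a\rangle*\langle b\rangle$. It
is a proper power exactly when its cyclic sequence of syllables is periodic, and
this is unaffected by $a\mapsto a^r$. This contradiction shows that $G_\varphi$
is hyperbolic. The relation $a^{n-2}xaxax^{-2}=1$ gives $N\le n$.

Suppose that $N<n$. By \pt{main}{upper}, a product of $N$ conjugates of some
nontrivial element is trivial. That element has exponent sum zero in $x$, so it
lies in $\bigcup_ix^{-i}Fx^i$. Conjugating the relation by a high power of $x$
turns it into a relation
\[ \prod_{i=1}^Nv_i\varphi^{p_i}(w)v_i^{-1}=1\qquad(v_i,w\in F,\ w\ne1,\ p_i\ge0). \]
If $w\in F_s\setminus F_{s+1}$, then $Q(t)=\sum t^{p_i}$ vanishes at an eigenvalue
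$\mu$ of $\varphi$ on $F_s/F_{s+1}$. If $s=1$, then $t^2+t+r$ divides $Q$ in
$\mathbb Z[t]$, and putting $t=1$ shows that $n$ divides $N$. If $s=2$, then
$Q(r)=0$, although $r>0$. If $s\ge3$, then $|\mu|\ge r^{3/2}>r$, whereas
comparing the leading term of $Q(\mu)$ with the others gives
$|\mu|\le N-1\le r$. Each case is impossible, so $N=n$.

\subsection*{Part \pt{main}{weeks}}
Regard $G$ as a torsion-free subgroup of $\mathrm{PSL}_2(\mathbb C)$, and suppose
that $N$ is $3$ or $4$. By \pt{alg}{tf}, there is a relation $h_1\cdots h_N=1$
with $h_i=hx^{a_i}$, where $h$ and $x$ do not commute. We may assume that $x$ is
diagonal. No entry of $h$ is zero. Otherwise $x$ and $hxh^{-1}$ would share one
fixed point, hence both, and $h$ would be diagonal or of order two.

We can therefore multiply a lift of $h$ on the right by a diagonal matrix to make
its trace zero, and then conjugate everything by a diagonal matrix to make the
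result symmetric. In this way each $h_i$ is represented in
$\mathrm{SL}_2(\mathbb C)$ by $JD_i$, where
\[ J=\begin{pmatrix}p&q\\q&-p\end{pmatrix},\quad pq\ne0,\qquad
D_i=\begin{pmatrix}t_i&0\\0&t_i^{-1}\end{pmatrix}. \]
Here $t_i\ne\pm1$, since $G$ has no element of order two. The matrix $JD_iJ$ is
symmetric, with nonzero off-diagonal entry $pq(t_i-t_i^{-1})$.

The relation now has the form $PD_2QD_N=\pm I$, where $P=JD_1J$, and where $Q=J$
if $N=3$ and $Q=JD_3J$ if $N=4$. Transposing it and permuting cyclically gives
$PD_NQD_2=\pm I$, with the same sign. So the diagonal matrix $D_N^{-1}D_2$
commutes with the nondiagonal matrix $Q$, and is scalar. Thus $h_2=h_N$. The same
argument applies to each cyclic permutation of the relation. If $N=3$, we get
$h_1=h_2=h_3$ and $h_1^3=1$, which is impossible. If $N=4$, we get
$(h_1h_2)^2=1$, whence $h_1h_2=1$ and $N\le2$ by Lemma~\ref{alg}. Therefore
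$N\ge5$.

Finally, the first relator in \eqref{W} is
$(ab)(ab)(ab^{-1})(a)(ab^{-1})$, and the generators $a$ and $b$ do not commute.
So $N=5$ for the Weeks manifold.
\end{proof}

\end{document}
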